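\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Invariant random subgroups and\\ hereditarily just infinite amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct finitely generated, residually finite, amenable groups that are hereditarily just infinite and not virtually cyclic. They share two rigidity properties of $\mathrm{SL}_3(\Z)$: a nontrivial ergodic invariant random subgroup has finite index, and a character other than the regular one comes from a finite quotient.

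A variant of the construction gives an infinite, finitely generated, amenable simple group with only the two trivial ergodic invariant random subgroups and only the two trivial characters. The proofs carry the commutator technique of Bencs and T\'oth from rooted trees to limits of partial wreath products.
\end{abstract}

\section{Introduction}

Let $G$ be a countable group. An \emph{invariant random subgroup} (IRS) of $G$ is a random subgroup whose law is unchanged by conjugation \cite{AGV}. A \emph{trace} on $G$ is a positive definite class function $\tau$ with $\tau(1)=1$, and the extreme traces are called \emph{characters}. A normal subgroup is an IRS, and an IRS $H$ gives the trace $g\mapsto\mathbb{P}[g\in H]$. The trivial subgroup gives the \emph{regular} trace $\delta_1$.

Higher rank lattices have very few of these objects. The nontrivial ergodic IRS's of $\mathrm{SL}_3(\Z)$ have finite index by Stuck and Zimmer \cite{SZ}, and its non-regular characters are finite dimensional by Bekka \cite{Bek}. Amenable groups tend to have many. Vershik \cite{Ver} found a continuum of ergodic IRS's in the finitary symmetric group, and Bencs and T\'oth \cite{BT} found a continuum in every weakly branch group. The amenable simple groups of Juschenko and Monod \cite{JM} have infinitely many ergodic IRS's and characters, see Zheng \cite{Zhe} and Dudko and Medynets \cite{DM26}. There are rigid amenable groups, such as $\mathrm{PSL}_2(\overline{\mathbb{F}}_p)$ \cite{PT}, but these are locally finite.

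For finitely generated amenable groups there is an older problem concerning normal subgroups alone. An infinite group is \emph{just infinite} if its nontrivial normal subgroups have finite index. It is \emph{hereditarily just infinite} if it is residually finite and all its finite index subgroups are just infinite. By the trichotomy of Wilson and Grigorchuk \cite{Wil71,Gri00}, a finitely generated just infinite group is a branch group, or is virtually a finite power of a simple group or of a hereditarily just infinite group. The Grigorchuk group is an amenable branch group, and \cite{JM} provides amenable simple groups. Whether the third class contains an amenable group that is not virtually cyclic is a question going back to Grigorchuk. See the surveys \cite{Gri05,Gri14}, and \cite{Gri26} for the role of this class in the Gap Conjecture. As far as we know, all earlier finitely generated examples other than $\Z$ and $D_\infty$ are non-amenable, including the torsion groups of Ershov and Jaikin-Zapirain \cite{EJ}. We answer the question positively.

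\begin{theorem}\label{thm:hji}
There are continuum many pairwise non-isomorphic $3$-generated amenable groups that are hereditarily just infinite and not virtually cyclic.
\end{theorem}

We obtain this from a stronger statement about random subgroups.

\begin{theorem}\label{thm:irs}
The groups in Theorem \ref{thm:hji} can be chosen so that every ergodic IRS is either the trivial subgroup or a uniform random conjugate of a finite index subgroup.
\end{theorem}

In particular, every ergodic measure preserving action of these groups on an atomless standard probability space is essentially free. Changing one ingredient of the construction removes the finite quotients as well.

\begin{theorem}\label{thm:simple}
There is an infinite $3$-generated amenable simple group $G$ whose only ergodic IRS's are $\{1\}$ and $G$.
\end{theorem}

We know of no earlier infinite finitely generated amenable group with this property. All three theorems follow from our main result, which determines the characters.

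\begin{theorem}\label{thm:characters}
The groups in Theorems \ref{thm:hji}--\ref{thm:simple} can be chosen so that every character other than $\delta_1$ is the normalized character of an irreducible representation of a finite quotient.
\end{theorem}

The key idea comes from \cite[Proposition 4.6]{BT}. There a fixed element $s$ is conjugated by the rigid stabilizers of vertices that it moves. If a subgroup contains a positive proportion of these conjugates, then their ratios have large projections, and commutators of elements with nearly disjoint supports isolate single coordinates. We replace rigid stabilizers by the lamps of a wreath product and use both halves of this argument. The first half shows that traces are close to traces of finite subgroups. The second half produces surjections onto amenable wreath products.

Rigid stabilizers at disjoint vertices commute, and this prevents a branch group from being hereditarily just infinite. We therefore let two lamps commute only when they are close to each other. That is enough for the argument above, and it leaves room to repeat the construction.

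Partial wreath products are the standard finitely presented covers of wreath products \cite{Bau,Cor}. Amenable direct limits of non-amenable groups appear in \cite{OOS}, and towers of finite wreath products were used by Wilson \cite{Wil10} to build hereditarily just infinite \emph{profinite} groups. The homomorphisms in Subsection \ref{subsec:onto} are a form of bending \cite{JoM}.

Our method gives no upper bound on growth, so the stronger form of Grigorchuk's question is not settled here.

\begin{problem}
Is there a hereditarily just infinite group of intermediate growth?
\end{problem}

Section \ref{sec:prelim} fixes notation and proves the basic estimate for traces. The groups are built in Section \ref{sec:construction}. We prove Theorem \ref{thm:characters} in Section \ref{sec:traces} and derive Theorems \ref{thm:hji}--\ref{thm:simple} in Section \ref{sec:cor}. The Appendix verifies the two examples on which the construction rests.

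\section{Preliminaries}\label{sec:prelim}

\subsection{Partial wreath products}

Let $A$ and $B$ be groups, and let $E\subseteq B\setminus\{1\}$ be symmetric. The \emph{partial wreath product} is
\[
\Gamma(A,B,E)=(A*B)\big/\big\langle\!\big\langle\, [A,eAe^{-1}] : e\in E \,\big\rangle\!\big\rangle .
\]
For $v\in B$ we call $A_v=vAv^{-1}$ the \emph{lamp} at $v$, and we write $a_v=vav^{-1}$ for $a\in A$. We have $\Gamma(A,B,E)=W\rtimes B$, where $W$ is the free product of the lamps modulo the relations $[A_v,A_{v'}]=1$ for $v^{-1}v'\in E$.

For $E=B\setminus\{1\}$ this is the restricted regular wreath product $A\wr B$. In that case we view $W$ as the group of finitely supported functions $B\to A$. Every $\Gamma(A,B,E)$ maps onto $A\wr B$.

A finite set $Z\subseteq B$ is a \emph{clique} if $v^{-1}v'\in E$ for all distinct $v,v'\in Z$. The lamps over a clique generate their direct product, which we denote by $A^Z$.

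\begin{lemma}\label{lem:lift}
Let $A$ be finite, $\Lambda$ finitely generated and $\Gamma$ finitely presented. Every epimorphism $\Gamma\to A\wr\Lambda$ lifts to an epimorphism $\Gamma\to\Gamma(A,\Lambda,E)$ for some finite $E$.
\end{lemma}

\begin{proof}
The group $A\wr\Lambda$ is the direct limit of the groups $\Gamma(A,\Lambda,E)$ over finite $E$, and the connecting maps are onto. The finitely many relations of $\Gamma$ hold at some finite stage, so the map lifts. Each of the finitely many generators of $A*\Lambda$ equals the image of an element of $\Gamma$ in the limit. These equalities also hold at a finite stage.
\end{proof}

\subsection{Traces}

We refer to \cite{BH} for background. A trace $\tau$ on $G$ determines a von Neumann algebra $M$, generated by a unitary image of $G$, with a faithful normal trace extending $\tau$. We use the same letter for a group element and its image. The GNS representation of $\tau$ is the action of $G$ on $L^2(M)$ by left multiplication, and $\|x\|_2^2=\tau(x^*x)$.

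If $K$ is normal in $G$, the projection onto the $K$-fixed vectors is central in $M$. The trace $\tau$ is a character exactly when $M$ is a factor. For a finite subgroup $F$ we write $\av(F)=|F|^{-1}\sum_{f\in F}f$ for the projection onto the $F$-fixed vectors. We will use that $|\tau(qx)|\le\tau(q)\|x\|$ for every projection $q\in M$ and every $x\in M$.

\subsection{Elements that move lamps}

The next lemma is the first half of the argument from \cite{BT}, with Schur orthogonality in place of counting. Averaging over conjugates is also a standard way to bound characters, see for instance \cite{DM14,PT}.

\begin{lemma}\label{lem:move}
Let $\tau$ be a trace on a group $G$, and let $F_1,\dots,F_r\le G$ be pairwise commuting subgroups isomorphic to $\Alt(n)$, where $n\ge6$. Put $p=\av(F_1)\cdots\av(F_r)$. If $g\in G$ and $gF_ig^{-1}$ commutes with $F_i$ for every $i$, then
\[
\big|\tau\big((1-p)g\big)\big|\le\frac1{n-1}.
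\]
\end{lemma}

\begin{proof}
Put $p_i=\av(F_i)$ and $q_i=p_1\cdots p_{i-1}(1-p_i)$. The $q_i$ are projections with sum $1-p$, and $q_i$ commutes with $F_i$. Hence $\tau(q_ig)=\tau(q_i\,aga^{-1})$ for $a\in F_i$. Averaging over $a$ gives
\[
\tau(q_ig)=\tau(q_iT_ig),\qquad T_i=\frac1{|F_i|}\sum_{a\in F_i}a\cdot(gag^{-1})^{-1}.
\]
The map $(a,a')\mapsto a\cdot ga'g^{-1}$ is a unitary representation of $F_i\times F_i$. On an irreducible constituent $\rho\otimes\rho'$ the operator $T_i$ is the average of $\rho(a)\otimes\rho'(a^{-1})$. By Schur orthogonality this is $0$ if $\rho\not\cong\rho'$, and it is the tensor flip divided by $\dim\rho$ if $\rho=\rho'$.

Nontrivial irreducible representations of $\Alt(n)$ have dimension at least $n-1$, so $\|(1-p_i)T_i\|\le1/(n-1)$. Therefore $|\tau(q_ig)|\le\tau(q_i)/(n-1)$. Now sum over $i$.
\end{proof}

\section{Limits of partial wreath products}\label{sec:construction}

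In this section we build a sequence of partial wreath products, each a quotient of the previous one. To get from one term to the next, we map it onto an amenable wreath product and then keep only finitely many of the commutation relations.

\subsection{Good quotients}

We call $\Gamma=\Gamma(A,B,E)$ \emph{sparse} if $A=\Alt(n)$ for a prime $n\ge17$, the group $B$ is finite and $3$-generated, and
\[
|B|>400(|E|+1)^2.
\]
A sparse group is finitely presented. Given a sparse $\Gamma$, fix $w\in B\setminus(E\cup\{1\})$ and put
\[
D=(E\cup\{1\})\cup w(E\cup\{1\}),\qquad \Gamma^*=\Gamma\big(A,B,D^{-1}D\setminus\{1\}\big).
\]
Then $\Gamma^*$ is a quotient of $\Gamma$, the set $D$ is a clique of $\Gamma^*$, and $|D^{-1}D|<|B|/100$.

\begin{definition*}
A \emph{good quotient} of $\Gamma$ is a quotient $\Lambda$ of $\Gamma^*$, together with an infinite free abelian normal subgroup $V$ of finite index, such that $P=\Lambda/V$ has the following properties.
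\begin{enumerate}
\item[(G1)] For every clique $Z$ of $\Gamma^*$, the set $A^ZB$ maps injectively to $P$.
\item[(G2)] The image of $A^D\cup A^Dw$ contains no nontrivial conjugacy class of $P$.
\end{enumerate}
\end{definition*}

\begin{lemma}\label{lem:good}
Every sparse group has good quotients of both of the following types.
\begin{enumerate}
\item[(a)] $P=A\wr B$, and $\Gamma\to P$ is the natural map.
\item[(b)] $P=\Alt(\Omega)$ with $\Omega=B\times\{1,\dots,n-11\}$. Here $W$ maps onto $P$, and $B$ acts on $\Omega$ by left translation of the first coordinate.
\end{enumerate}
\end{lemma}

The proof is in the Appendix. Type (a) will give the residually finite groups, and type (b) the simple group.

\subsection{Surjections onto wreath products}\label{subsec:onto}

The next proposition makes the induction possible. Its proof ends with the second half of the argument from \cite{BT}.

\begin{proposition}\label{prop:onto}
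Let $\Lambda$ be a good quotient of a sparse group $\Gamma$. For every sufficiently large prime $n'$, the map $\Gamma\to\Lambda$ lifts to an epimorphism $\Phi:\Gamma\to\Alt(n')\wr\Lambda$.
\end{proposition}

\begin{proof}
By (G1) we may regard $B$ and $A^D$ as subgroups of $\Lambda$ with trivial intersection. In this proof $A_v$ denotes the image in $\Lambda$ of the lamp at $v\in B$. Put
\[
L=A^E\le A^D,\qquad X=A^D\cup A^Dw.
\]
Choose representatives $u_1,\dots,u_r\in\Lambda$ for the elements of $P$ such that the finite sets $(BA^D\cup A^Dw)u_i$ are pairwise disjoint. This is possible because $V$ is infinite.

Let $q_2=3,q_3,\dots,q_r$ be distinct odd primes, and let $q_1=n'$ be any larger prime. Put $A'=\Alt(n')$ and pick a $q_i$-cycle $x_i\in A'$ for each $i$. A transitive group of prime degree is primitive, so by Jordan's theorem on $3$-cycles any conjugates of $x_1$ and $x_2$ generate $A'$.

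\medskip\noindent\textbf{The homomorphism.}
Let $z:\Lambda\to A'$ be the function equal to $x_i$ on $Lu_i$ for each $i$, and to $1$ elsewhere. As an element of $A'\wr\Lambda$ it commutes with $L$. For $v\in B$ the element $z_v=vzv^{-1}$ is supported on $\bigcup_ivLu_i$. If $v\ne1$ this set is disjoint from the support of $z$, so $z_v$ commutes with $z$. Define
\[
\Phi(b)=b\quad(b\in B),\qquad \Phi(a)=za_1z^{-1}\quad(a\in A).
\]

Let $e\in E$. The element $z$ commutes with $A_e\le L$. The element $z_e$ commutes with $eLe^{-1}$, which contains $A_1$ because $e^{-1}\in E$. Hence $\Phi(A)$ and $e\Phi(A)e^{-1}$ are the conjugates of $A_1$ and $A_e$ by the same element $zz_e$, and so they commute. Thus $\Phi$ is a homomorphism on $\Gamma$, and it lifts $\Gamma\to\Lambda$.

Let $S$ be the group of functions $\Lambda\to A'$ that lie in $\Phi(\Gamma)$. To prove surjectivity it suffices to show that $S$ contains all functions supported on $\{1\}$.

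\medskip\noindent\textbf{Elements with known support.}
Fix $1\ne a\in A$, and put $y=a_1$ and $y'=a_w$. These are commuting elements of $A^D$. Consider the functions that are supported on $\bigcup_iXu_i$ and take values in $\langle x_i\rangle$ on $Xu_i$. They form an abelian group normalized by $A^D$, which we write additively. It contains $z$, and it contains $z_w$ because $wL=A^{wE}w\subseteq A^Dw$. We have
\[
zyz^{-1}=\big((1-y)z\big)\cdot y,\qquad z_wy'z_w^{-1}=\big((1-y')z_w\big)\cdot y'.
\]
The commutator of these two elements of $\Phi(\Gamma)$ is the function
\[
s=(1-y)(1-y')(z-z_w)\in S.
\]
Since $1,w\notin E$, none of $y,y',yy'$ lies in $L$. Also $z_w$ is trivial on $A^Du_i$. It follows that $s(u_i)=x_i$ for every $i$.

The orders $q_i$ are pairwise coprime, so some power of $s$ is supported on $Xu_i$ and has value $x_i$ at $u_i$. Conjugate this power by an element of $\Phi(\Gamma)$ lying over $u_i^{-1}$. We obtain $t_i\in S$, supported on $u_i^{-1}Xu_i$, such that $t_i(1)$ is conjugate to $x_i$.

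\medskip\noindent\textbf{Isolating one coordinate.}
Evaluation at $1$ maps $S$ onto $A'$, since $t_1(1)$ and $t_2(1)$ generate $A'$. Let $N_i$ consist of the elements of $S$ supported on $u_i^{-1}Xu_i$. This is a normal subgroup of $S$ containing $t_i$. As $A'$ is simple, evaluation maps $N_i$ onto $A'$. As $A'$ is perfect, the same holds for
\[
[N_1,[N_2,\dots,[N_{r-1},N_r]\dots]].
\]

This last group is supported on $\bigcap_iu_i^{-1}Xu_i$. Let $\lambda$ lie in this intersection. All conjugates of its image in $P$ lie in the image of $X$, so $\lambda\in V$ by (G2). Then $u_1\lambda u_1^{-1}\in X\cap V$, which is $\{1\}$ by (G1). Hence $\lambda=1$, and the proof is complete.
\end{proof}

\subsection{The construction}\label{subsec:limit}

Choose one of the types (a) and (b), to be used at every step. We define sparse groups $\Gamma_j=\Gamma(\Alt(n_j),B_j,E_j)$ and epimorphisms $\Gamma_j\to\Gamma_{j+1}$. We start from the $3$-generated group
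\[
\Gamma_0=\Alt(17)*\Z/401\Z,\qquad E_0=\emptyset.
\]
Write $b_j:\Gamma_0\to B_j$ for the composition $\Gamma_0\to\Gamma_j\to B_j$. We also regard $B_j$ as a subgroup of $\Gamma_j$.

Fix a finite symmetric generating set of $\Gamma_0$. For a quotient $Q$ of $\Gamma_0$, let $\rho_k(Q)$ be the $2k$-th root of the proportion of words of length $2k$ that are trivial in $Q$. This number cannot decrease when we pass to a further quotient. By Kesten's criterion \cite{Kes}, $Q$ is amenable if and only if $\sup_k\rho_k(Q)=1$.

Along with the groups we choose finite sets $\emptyset=S_0\subseteq S_1\subseteq\dots\subseteq\Gamma_0$. Suppose that $\Gamma_j$ and $S_j$ are given. Let $S_{j+1}$ contain $S_j$, the ball of radius $j+1$, and a preimage of every element of the subgroup $B_j\le\Gamma_j$. Take a good quotient $\Lambda_j$ of $\Gamma_j$ of the chosen type, with $P_j=\Lambda_j/V_j$. By Proposition \ref{prop:onto} there are a prime $n_{j+1}>n_j$ and an epimorphism $\Gamma_j\to A'\wr\Lambda_j$, where $A'=\Alt(n_{j+1})$.

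The group $A'\wr\Lambda_j$ is amenable, so $\rho_k(A'\wr\Lambda_j)\ge1-1/(j+1)$ for some $k$. There is also a finite set $Z\subseteq\Lambda_j$ such that every $\gamma\in S_{j+1}$ maps to an element $f_\gamma\lambda_\gamma$ with $f_\gamma\in(A')^Z$ and $\lambda_\gamma\in\Lambda_j$.

By Lemma \ref{lem:lift}, the epimorphism lifts to an epimorphism onto $\Gamma(A',\Lambda_j,E')$ for some finite $E'$. Enlarging $E'$, we arrange that in this group the bound on $\rho_k$ holds, the equalities $\gamma=f_\gamma\lambda_\gamma$ hold, and all the sets $Z\cup\lambda_\gamma Z$ are cliques.

Finally, choose a prime $\ell_j>|P_j|$ so large that $E'\cup\{1\}$ embeds in
\[
B_{j+1}=\Lambda_j/\ell_jV_j
\]
and $|B_{j+1}|>400(|E'|+1)^2$. Let $E_{j+1}$ and $Z_{j+1}$ be the images of $E'$ and $Z$. Then $\Gamma_{j+1}=\Gamma(A',B_{j+1},E_{j+1})$ is sparse, and it is a quotient of $\Gamma(A',\Lambda_j,E')$ and hence of $\Gamma_j$.

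For $j\ge1$ we have obtained the following properties, where lamps are those of $\Gamma_j$.
\begin{enumerate}
\item[(P1)] The map $b_{j+1}$ is the composition $\Gamma_0\to\Gamma_j\to\Lambda_j\to B_{j+1}$.
\item[(P2)] If $\gamma\in S_j$, then $Z_j\cup b_j(\gamma)Z_j$ is a clique of $\Gamma_j$, and the image of $\gamma$ in $\Gamma_j$ lies in $A^{Z_j}b_j(\gamma)$.
\item[(P3)] $\rho_k(\Gamma_j)\ge1-1/j$ for some $k$.
\end{enumerate}
Let $G$ be the direct limit of the groups $\Gamma_j$.

\begin{lemma}\label{lem:limit}
The group $G$ is infinite, $3$-generated and amenable. If $\gamma\in\Gamma_0$ is nontrivial in $G$, then $b_j(\gamma)\ne1$ for all large $j$.

In type (a), the maps $b_j$ factor through $G$, and their kernels $K_j\le G$ form a descending chain with trivial intersection.
\end{lemma}

\begin{proof}
Amenability follows from (P3). If $G$ were finite, it would be finitely presented and so equal to some $\Gamma_j$. But $\Gamma_j$ maps onto the infinite group $\Lambda_j$.

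Let $\gamma\in S_j$ be nontrivial in $G$. Its image in $\Gamma_j$ is a nontrivial element of $A^{Z_j}B_j$ by (P2). By (G1) it stays nontrivial in $P_j$, so $b_{j+1}(\gamma)\ne1$ by (P1).

In type (a), the map $b_j$ is the composition of $b_{j+1}$ with $B_{j+1}\to P_j\to B_j$. Hence it factors through every $\Gamma_l$, and therefore through $G$. The remaining assertions follow.
\end{proof}

\section{Traces on the limit groups}\label{sec:traces}

Throughout this section $G$ is one of the groups just constructed, and $\tau$ is a trace on $G$. Elements of $\Gamma_0$ and of $\Gamma_j$ act on $L^2(M)$ through their images in $G$. In particular the finite subgroup $B_j\le\Gamma_j$ acts. Put
\[
\varepsilon_j=\frac1{n_j-1},\qquad p_j=\av(A^{Z_j}).
\]

The proof has three parts. We first compare $\tau(\gamma)$ with the value of $\tau$ at $b_j(\gamma)\in B_j$. Next we show that a fixed vector in the limit can be recovered from fixed vectors of subgroups of $B_j$. Finally we bound the remaining irreducible characters of $B_j$.

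\subsection{Reduction to finite subgroups}

\begin{lemma}\label{lem:compare}
Let $\gamma\in S_j$ and suppose that $b=b_j(\gamma)\ne1$. Then
\[
\big|\tau\big((1-p_j)b\big)\big|\le\varepsilon_j
\qquad\text{and}\qquad
|\tau(\gamma)-\tau(b)|\le2\varepsilon_j.
\]
\end{lemma}

\begin{proof}
By (P2) we have $\gamma=fb$ in $\Gamma_j$ with $f\in A^{Z_j}$, and $Z_j\cup bZ_j$ is a clique. For $u\in Z_j$, both $b$ and $\gamma$ therefore conjugate $A_u$ to $A_{bu}$. Since $bu\ne u$, this lamp commutes with $A_u$.

Lemma \ref{lem:move} now bounds both $|\tau((1-p_j)b)|$ and $|\tau((1-p_j)\gamma)|$ by $\varepsilon_j$. Moreover $p_jf=p_j$, so $\tau(p_j\gamma)=\tau(p_jb)$.
\end{proof}

\begin{lemma}\label{lem:average}
Let $K\le G$ be an infinite subgroup that fixes no nonzero vector of $L^2(M)$. Let $\widetilde K$ be its preimage in $\Gamma_0$, and put $e_j=\av\big(b_j(\widetilde K)\big)$. Then $\tau(e_j)\to0$.
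\end{lemma}

\begin{proof}
Choose $\gamma_1,\dots,\gamma_m\in\widetilde K$ with distinct images in $G$, and put $y=\frac1m\sum_ib_j(\gamma_i)$. We have $ye_j=e_jy=e_j$, so $e_j\le y^*y$. For large $j$ and $i\ne i'$, the element $\gamma_i^{-1}\gamma_{i'}$ lies in $S_j$, and it has nontrivial image in $B_j$ by Lemma \ref{lem:limit}. Lemma \ref{lem:compare} then gives
\[
\|(1-p_j)e_j\|_2^2=\tau\big((1-p_j)e_j\big)\le\tau\big((1-p_j)y^*y\big)\le\frac1m+\varepsilon_j.
\]
As $m$ is arbitrary, $\|(1-p_j)e_j\|_2\to0$.

Now fix $\gamma\in\widetilde K$. For large $j$ we can write $\gamma=f\,b_j(\gamma)$ with $f\in A^{Z_j}$. Since $b_j(\gamma)e_j=e_j$ and $(f-1)p_j=0$, we get
\[
\|\gamma e_j-e_j\|_2=\|(f-1)(1-p_j)e_j\|_2\le2\|(1-p_j)e_j\|_2\longrightarrow0.
\]
Thus every weak limit point of the bounded sequence $(e_j)$ in $L^2(M)$ is fixed by $K$, and so is zero. Hence $\tau(e_j)=\langle e_j,1\rangle\to0$.
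\end{proof}

\subsection{Characters of the finite subgroups}

Characters of finite groups are not normalized in this subsection. We say that such a character is \emph{trivial on} a subgroup if that subgroup lies in the kernel of the representation. The first lemma passes from $P_j$ to $B_{j+1}$.

\begin{lemma}\label{lem:clifford}
Let $N$ be the image in $P_j$ of the subgroup $W\le\Gamma_j$ generated by the lamps, and let $b\in B_{j+1}$. Suppose that $\eta\ge0$ and that $|\psi(b)|\le\eta\,\psi(1)$ for every irreducible character $\psi$ of $P_j$ that is nontrivial on $N$. Then
\[
|\chi(b)|\le(\eta+\varepsilon_j)\chi(1)
\]
for every irreducible character $\chi$ of $B_{j+1}$ that is nontrivial on the preimage of $N$.
\end{lemma}

\begin{proof}
Write $V=V_j$ and $\ell=\ell_j$. If $\chi$ is trivial on $V/\ell V$, there is nothing to prove.

Otherwise, by Clifford's theorem, the representation is a sum of weight spaces for $V/\ell V$. These have equal dimension and are indexed by a $P_j$-orbit $O$ of nontrivial linear characters. Hence $|\chi(b)|/\chi(1)$ is at most the proportion of points of $O$ fixed by $b$.

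We claim that $N$ has no fixed point in $O$. The image $\overline W$ of $W$ in $\Lambda_j$ is perfect and has finite index. So the transfer from $\overline W$ to its abelian normal subgroup $V\cap\overline W$ is trivial. On $V\cap\overline W$ the transfer is the norm $v\mapsto\sum_{x\in N}xv$. Since $V$ is torsion-free, the norm vanishes on all of $V$. A linear character of $V/\ell V$ fixed by $N$ therefore has order dividing both $|N|$ and $\ell$. As $\ell>|N|$ is prime, it is trivial. This proves the claim.

The group $N$ is generated by copies of $\Alt(n_j)$, so each of its orbits on $O$ has at least $n_j$ points. The $N$-fixed part of the permutation representation $\mathbb{C}[O]$ thus has dimension at most $|O|/n_j$. Because $N$ is normal, the complement is a sum of irreducible representations of $P_j$ that are nontrivial on $N$. Taking the trace of $b$, we see that $b$ fixes at most $(1/n_j+\eta)|O|$ points.
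\end{proof}

\begin{lemma}\label{lem:typea}
In type (a), let $1\le i<j$ and let $b\in B_j$ have nontrivial image in $B_i$. Then $|\chi(b)|\le2\varepsilon_i\chi(1)$ for every irreducible character $\chi$ of $B_j$ that does not factor through $B_i$.
\end{lemma}

\begin{proof}
Choose $l$ with $i\le l<j$ such that $\chi$ factors through $B_{l+1}$ but not through $B_l$. The image of $b$ in $P_l=\Alt(n_l)\wr B_l$ moves every lamp to a different one. In an irreducible representation of $P_l$ that is nontrivial on the product $N$ of all lamps, we have $\av(N)=0$. By Lemma \ref{lem:move}, the hypothesis of Lemma \ref{lem:clifford} holds at level $l$ with $\eta=\varepsilon_l$. The preimage of $N$ is the kernel of $B_{l+1}\to B_l$, so we obtain the bound $2\varepsilon_l\le2\varepsilon_i$.
\end{proof}

For type (b) we use a theorem of Larsen and Shalev \cite{LS}. If $\sigma\in\Sym(m)$ has no fixed points, then $|\chi(\sigma)|\le\chi(1)^{1/2+o(1)}$ for every irreducible character $\chi$ of $\Sym(m)$, uniformly as $m\to\infty$.

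\begin{lemma}\label{lem:typeb}
In type (b) there are numbers $\eta_j\to0$ with the following property. If $\gamma\in\Gamma_0$ maps to a nontrivial element of the subgroup $B_j\le\Gamma_j$, then $|\chi(b_{j+1}(\gamma))|\le\eta_j\chi(1)$ for every nontrivial irreducible character $\chi$ of $B_{j+1}$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the image of $\gamma$ in $P_j=\Alt(\Omega)$. It has no fixed points, and it has at least two cycles, all of the same length. In particular it commutes with an odd permutation.

Let $\psi$ be a nontrivial irreducible character of $\Alt(\Omega)$, and let $\widehat\psi$ be an irreducible character of $\Sym(\Omega)$ above it. The constituents of the restriction of $\widehat\psi$ are conjugate under $\Sym(\Omega)$, so they agree at $\sigma$. Thus $\psi(\sigma)/\psi(1)=\widehat\psi(\sigma)/\widehat\psi(1)$.

Since $\widehat\psi(1)\ge|\Omega|-1$ and $|\Omega|\to\infty$, this ratio tends to $0$ uniformly by the theorem just quoted. Now apply Lemma \ref{lem:clifford}, with $N=P_j$.
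\end{proof}

\subsection{Proof of the main result}

\begin{proposition}\label{prop:main}
Suppose that no finite index normal subgroup of $G$ fixes a nonzero vector in the GNS representation of $\tau$. Then $\tau=\delta_1$. In type (a) it suffices to assume this for the subgroups $K_i$, and in type (b) for $G$ itself.
\end{proposition}

\begin{proof}
Let $\gamma\in\Gamma_0$ be nontrivial in $G$. For all large $j$, Lemmas \ref{lem:limit} and \ref{lem:compare} give
\begin{equation}\label{eq:compare}
b_j(\gamma)\ne1,\qquad |\tau(\gamma)-\tau(b_j(\gamma))|\le2\varepsilon_j.
\end{equation}
The restriction of $\tau$ to $B_j$ is a convex combination of normalized irreducible characters. Those that are trivial on a normal subgroup $F\le B_j$ have total weight $\tau(\av(F))$.

\medskip\noindent\textbf{Type (a).}
Fix $i\ge1$ with $b_i(\gamma)\ne1$, and apply Lemma \ref{lem:average} to $K=K_i$. For $j>i$ the projection $e_j$ is the average over the kernel of $B_j\to B_i$. By Lemma \ref{lem:typea} and (\ref{eq:compare}),
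\[
|\tau(\gamma)|\le2\varepsilon_j+\tau(e_j)+2\varepsilon_i
\]
for large $j$. Letting first $j$ and then $i$ tend to infinity, we get $\tau(\gamma)=0$.

\medskip\noindent\textbf{Type (b).}
Apply Lemma \ref{lem:average} to $K=G$, so that $e_j=\av(B_j)$. For large $j$ choose $\gamma'\in S_{j+1}$ whose image in $\Gamma_j$ is the element $b_j(\gamma)$ of the subgroup $B_j$. Then $\tau(\gamma')=\tau(b_j(\gamma))$, and $b_{j+1}(\gamma')\ne1$ by (G1). Combining (\ref{eq:compare}), Lemma \ref{lem:compare} for $\gamma'$, and Lemma \ref{lem:typeb}, we get
\[
|\tau(\gamma)|\le2\varepsilon_j+2\varepsilon_{j+1}+\tau(e_{j+1})+\eta_j.
\]
The right hand side tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:characters}]
We prove the statement for all the groups of Subsection \ref{subsec:limit}. The next section shows that they satisfy Theorems \ref{thm:hji}--\ref{thm:simple}.

Let $\tau\ne\delta_1$ be a character of $G$. By Proposition \ref{prop:main}, a finite index normal subgroup $K$ fixes a nonzero vector. The projection onto the $K$-fixed vectors is central in the factor $M$, so it equals $1$. Hence $\tau$ is a character of the finite group $G/K$.
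\end{proof}

\begin{remark}
In this proof we may take $K=K_i$ for some $i$ in type (a), and $K=G$ in type (b). As $G$ is infinite, $\delta_1$ is not the normalized character of a finite dimensional representation. So in type (a) every finite quotient of $G$ factors through some $B_i$. In type (b) the only characters are $\delta_1$ and the constant $1$, and $G$ has no nontrivial finite quotient.
\end{remark}

\section{Corollaries of Theorem \ref{thm:characters}}\label{sec:cor}

\subsection{Invariant random subgroups}

\begin{proposition}\label{prop:irs}
Let $G$ be a group from Subsection \ref{subsec:limit}. Every IRS of $G$ is almost surely trivial or of finite index.
\end{proposition}

\begin{proof}
Suppose that an IRS has infinite index with positive probability. Conditioning on this invariant event, we obtain an IRS $H$ that has infinite index almost surely.

The trace $\tau(g)=\mathbb{P}[g\in H]$ is a matrix coefficient of the direct integral of the representations $\ell^2(G/H)$, given by the indicator of the trivial coset. The GNS representation of $\tau$ therefore embeds in this direct integral. A finite index subgroup of $G$ has only infinite orbits on $G/H$, so it fixes no nonzero vector. Proposition \ref{prop:main} gives $\tau=\delta_1$. Since $G$ is countable, $H=\{1\}$ almost surely.
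\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Let $G$ be of type (b). It is infinite, $3$-generated and amenable by Lemma \ref{lem:limit}, and it has no proper finite index subgroup by the Remark. By Proposition \ref{prop:irs}, its only ergodic IRS's are $\{1\}$ and $G$. Normal subgroups are ergodic IRS's, so $G$ is simple.
\end{proof}

\subsection{Hereditarily just infinite groups}

\begin{proof}[Proof of Theorems \ref{thm:hji} and \ref{thm:irs}]
Let $G$ be of type (a). By Lemma \ref{lem:limit} it is infinite, $3$-generated, amenable and residually finite. It has countably many finite index subgroups, each with finitely many conjugates. Proposition \ref{prop:irs} therefore gives the description of ergodic IRS's in Theorem \ref{thm:irs}.

Let $N$ be a normal subgroup of a finite index subgroup of $G$. Then $N$ has finitely many conjugates in $G$, and a uniform random one is an IRS. So $N$ is trivial or has finite index. Thus $G$ is hereditarily just infinite.

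By the Remark, the non-abelian composition factors of the finite quotients of $G$ are exactly the groups $\Alt(n_j)$, $j\ge0$. There are infinitely many of them, so $G$ is not virtually cyclic. They also determine the increasing sequence $(n_j)$. At each step of the construction there are infinitely many choices for $n_{j+1}$, so we obtain continuum many isomorphism types.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{lem:good}. We keep the notation of Section \ref{sec:construction} and write $\Gamma^*=W^*\rtimes B$.

\subsection{Good quotients of type (a)}

Let $P=A\wr B$, and let $K\le W^*$ be the kernel of $\Gamma^*\to P$. It has finite index, so it is finitely generated.

Pick $c\in B\setminus D^{-1}D$. Killing all lamps except $A_1$ and $A_c$ defines an epimorphism $W^*\to A*A$. The image of $K$ has finite index and lies in the kernel of $A*A\to A\times A$, which is a nontrivial free group. Hence $K$ has infinite abelianization.

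Let $V$ be the largest torsion-free abelian quotient of $K$. The kernel of $K\to V$ is normal in $\Gamma^*$, and we let $\Lambda$ be the quotient of $\Gamma^*$ by it. Then $\Lambda/V=P$, and (G1) is clear.

For (G2), note that $D\ne B$. A nontrivial $f\in A^D$ has a $B$-conjugate whose support is not contained in $D$. This conjugate lies neither in $A^D$ nor in $A^Dw$. Now let $f\in A^D$ be arbitrary, and pick $v\notin D$ and $1\ne a\in A$. Then
\[
a_v(fw)a_v^{-1}=a_vfa_{wv}^{-1}\,w.
\]
This element has coordinate $a$ at $v$, so it is not in $A^D\cup A^Dw$.

\subsection{Good quotients of type (b)}

We first find a generating set $J\subseteq B$ with ten elements, containing $1$, such that
\begin{equation}\label{eq:J}
xy^{-1}\notin D^{-1}D\quad\text{for all distinct }x,y\in J.
\end{equation}
Let $s_1,s_2,s_3$ generate $B$. For each $k$ choose $x_k,y_k\in B$ uniformly, all choices being independent, and define $z_k$ by $x_ky_kz_k=s_k$. Consider the list consisting of $1$ and these nine elements.

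The ratio $xy^{-1}$ of any two different entries is uniformly distributed. For entries not in the same triple this follows from independence. Within a triple the ratios are, up to inversion,
\[
x_ky_k^{-1},\qquad x_ks_k^{-1}x_ky_k,\qquad y_ks_k^{-1}x_ky_k,
\]
and in each of them one of the variables occurs exactly once. Since $90|D^{-1}D|<|B|$, some outcome has all $90$ ratios outside $D^{-1}D$. This gives $J$.

Put $m=n-11$, an even number, and $\Omega=B\times\{1,\dots,m\}$. Fix $c\in J\setminus\{1\}$, and define an $n$-element subset of $\Omega\times\Z$ by
\[
Y=\{(1,k,0):1\le k\le m\}\cup\{(x,1,0):x\in J\setminus\{1\}\}\cup\{(c,2,0),(c,3,1)\}.
\]
It projects bijectively to a set $\overline Y\subseteq\Omega$. Let $A=\Alt(Y)$ act simultaneously on all $\Z$-translates of $Y$, fixing the other points. Let $B$ act by left translation of the first coordinate.

The lamp $A_v$ moves only points whose first coordinate is in $vJ$. By (\ref{eq:J}), the sets $vJ$ and $v'J$ are disjoint whenever $1\ne v^{-1}v'\in D^{-1}D$. So we have an action of $\Gamma^*$. It commutes with the translations of $\Z$, and its image is thus a subgroup $\Lambda$ of $\Z^\Omega\rtimes\Sym(\Omega)$. Put $V=\Lambda\cap\Z^\Omega$.

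The points $(c,3,1)$ and $(c,2,0)$ lie in one orbit of $A_1$, while $(c,2,0)$ and $(c,3,0)$ lie in one orbit of $A_c$. The $\Lambda$-orbit of $(c,3,0)$ is therefore invariant under translation by $1$. So $\Lambda$ is infinite, and $V$ is an infinite free abelian group of finite index.

On $\Omega$, the lamp $A_v$ acts as $\Alt(v\overline Y)$. The sets $v\overline Y$ cover $\Omega$, and $v\overline Y$ meets $vx\overline Y$ for every $x\in J$. Alternating groups on two intersecting sets of size at least $3$ generate the alternating group on their union. As $J$ generates $B$, the lamps generate $\Alt(\Omega)$. The group $B$ acts by even permutations because $m$ is even. Hence $P=\Lambda/V=\Alt(\Omega)$.

Let $Z$ be a clique of $\Gamma^*$. The lamps over $Z$ have disjoint supports, so $A^Z$ acts faithfully on $\Omega$. Since $|ZJ|\le10|D^{-1}D|<|B|$, it also has a fixed point. As $B$ acts freely, (G1) follows.

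Finally, let $\omega\in\Omega$ be fixed by $A^D$. Every $\sigma\in A^D\cup A^Dw$ satisfies $\sigma^{-1}\omega\in\{\omega,w^{-1}\omega\}$. By $2$-transitivity, every nontrivial conjugacy class of $\Alt(\Omega)$ contains an element for which this fails. This proves (G2). \qed

\end{document}
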